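\documentclass[12pt]{amsart}
\usepackage{times,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}

\title{K\"ahler rigidity of Grassmannians and flag manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a compact K\"ahler manifold homeomorphic to the Grassmannian of $2$-planes in $\C^{n+2}$ is
biholomorphic to it, unless its canonical bundle is ample. We also prove that a Fano manifold homeomorphic to a
complete flag manifold $G/T$, of any type, is biholomorphic to it. A Fano manifold homeomorphic to an arbitrary
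generalized flag manifold is shown to have the first Chern class of an invariant complex structure, and at least as
many holomorphic vector fields as that structure.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

The subject of this paper is the extent to which topology determines the complex structures of the Grassmannians
$$
G_n=SU(n+2)/S(U(n)\times U(2))
$$
and of other generalized flag manifolds. The first three Grassmannians $G_n$ are the projective plane, the
four-dimensional quadric and the del Pezzo sixfold of degree five, and for them the classification of Fano manifolds
of large index is available. No such classification exists in the range of $G_n$ with $n\geq 4$.

\subsection{Grassmannians}

By theorems of Hirzebruch and Kodaira~\cite{HK} and Yau~\cite{Yau}, a K\"ahler manifold homeomorphic to a complex
projective space is biholomorphic to it. Brieskorn~\cite{Br} proved the same for quadrics of dimension at least
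three, leaving open, in even dimensions, the possibility of a second structure with ample canonical bundle. It is a
classical problem whether these results extend to the other Hermitian symmetric spaces, or to other homogeneous
spaces with $b_2=1$. A few individual cases follow from the classification of Fano manifolds; see for example
Kotschick and Thung~\cite{KTh}. To our knowledge no infinite series has been added since Brieskorn's work.

Our main result, Theorem~\ref{t:main}, is the analogue of Brieskorn's theorem for all the $G_n$:
\emph{a compact K\"ahler manifold homeomorphic to $G_n$ is biholomorphic to $G_n$, unless its canonical bundle is
ample.} We do not know whether the exceptional case can occur.

The closest earlier result is the theorem of Hwang and Mok~\cite{HM98} that irreducible Hermitian symmetric spaces
are rigid under K\"ahler deformation. There the manifold to be identified is a limit of copies of the model, and
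information about its rational curves is obtained by passing to the limit. In our situation there is no such
family.

\subsection{Flag manifolds}

When $b_2>1$, projectivizations of unstable bundles give many non-standard K\"ahler structures, already on the
manifold of complete flags in $\C^3$; compare~\cite{KTh}. The natural objects are then the Fano structures. We show
in Theorem~\ref{t:full} that \emph{a Fano manifold homeomorphic to a complete flag manifold $G/T$ is biholomorphic
to it.} For Fano deformations of $G/T$ this is due to Weber and Wi\'sniewski~\cite{WW}.

In general one flag manifold carries several inequivalent invariant complex structures. Extending an example of
Borel and Hirzebruch~\cite{BH}, Kotschick and Terzi\'c~\cite{KT} studied the two such structures on
$$
F_n=SU(n+2)/S(U(n)\times U(1)\times U(1)) \ ,
$$
one of which is the twistor space of $G_n$, and distinguished them by the Chern number $c_1^{2n+1}$. We shall see
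that, on any generalized flag manifold, every Fano structure has the first Chern class of an invariant one. In
particular, the two values of $c_1^{2n+1}$ found in~\cite{KT} are the only ones taken by Fano structures on $F_n$.

\subsection{Vector fields and rational curves}

The source of rigidity for $G_n$ is the following observation. For a Fano manifold $X$ homeomorphic to a flag
manifold, the Riemann--Roch theorem computes $\chi(X,T_X)+\chi(X,\Omega^1_X)$, although the higher Chern classes of
$X$ are unknown. The second summand is controlled by Hodge theory. It follows that $X$ has at least as many
holomorphic vector fields as the homogeneous model.

We let these vector fields act on the space of lines through a general point of $X$, following the method of
prolongations of Hwang and Mok~\cite{HM05}; compare also Fu and Hwang~\cite{FH}. Those papers assume that the tangent
directions of the lines form a smooth, irreducible and non-degenerate variety. We know none of this in advance, since
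the ample generator of the Picard group is not known to be very ample. Instead we use the vector fields to produce a
curve on which an adjoint bundle is negative. The first Pontryagin class then identifies the space of lines.

\subsection{Einstein metrics}

Together with the uniqueness theorem of Bando and Mabuchi~\cite{BM}, our results show that the manifolds $G_n$ and
$G/T$ each carry only one K\"ahler--Einstein metric of positive scalar curvature, up to scale and isometry, even
when the complex structure is allowed to vary.

\subsection*{Outline of the paper}

Section~\ref{s:index} contains the index calculations, for arbitrary generalized flag manifolds. In
Section~\ref{s:rays} we apply them to $G/T$ and to $F_n$. The rest of the paper is independent of
Section~\ref{s:rays}. In Section~\ref{s:lines} we calculate the canonical class of the space of lines on a Fano
manifold homeomorphic to $G_n$, and in Section~\ref{s:fields} we use vector fields to determine this space. The
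main theorem is proved in Section~\ref{s:main}. Section~\ref{s:final} discusses the limits of our results.

\section{The index theory of generalized flag manifolds}\label{s:index}

\subsection{Some general theory}

Let $M=G/H$, where $G$ is compact, simply connected and semisimple, and $H$ is the centralizer of a torus. We write
$2d$ for the real dimension of $M$, and recall some facts from~\cite{BH,Bott}.

The manifold $M$ is simply connected, and its cohomology is torsion-free and concentrated in even degrees. The
function $\nu\mapsto\nu^d$ on $H^2(M;\R)$ is, up to a non-zero constant, the product of the linear forms given by
the positive complementary coroots. The connected components of $\{\nu^d\neq 0\}$ are the K\"ahler cones of the
invariant complex structures $J$. Each $M_J=(M,J)$ is a Fano manifold with all its cohomology of type $(p,p)$, and
$H^i(M_J,T)=0$ for $i>0$. By the Borel--Weil theorem, a line bundle on $M_J$ with $h^0=1$ is trivial.

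If $X$ is a complex manifold homeomorphic to $M$, we identify the cohomology rings of $X$ and $M$. This identifies
the classes $w_2$ and, by Novikov's theorem~\cite{No}, the rational Pontryagin classes. On a Fano manifold we do not
distinguish between a line bundle and its first Chern class.

\subsection{The first Chern class and the automorphism group}

\begin{thm}\label{t:index}
Let $X$ be a Fano manifold homeomorphic to $M$. Then there is an invariant complex structure $J$ on $M$, inducing
the same orientation, such that
\begin{enumerate}
\item $c_1(X)=c_1(M_J)$,
\item $\chi(X,\lambda)=\chi(M_J,\lambda)$ for all $\lambda\in H^2(M;\Z)$, and
\item $h^0(X,T_X)\geq\dim\Aut(M_J)$.
\end{enumerate}
\end{thm}
\begin{proof}
As in~\cite{HK}, we write the Riemann--Roch theorem in the form
\begin{equation}\label{eq:RR}
\chi(X,\mathcal{E})=\int_X\ch(\mathcal{E})\,e^{c_1(X)/2}\,\hat A(X) \ .
\end{equation}
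The class $c=c_1(X)$ has $c^d>0$, so it is a K\"ahler class for some invariant $J$, and the two orientations agree.
Both $c$ and $c_1(M_J)$ reduce to $w_2$, so $c=c_1(M_J)+2\lambda$ with $\lambda$ integral. Now~\eqref{eq:RR} gives
$$
1=\chi(X,\OO_X)=\chi(M_J,\lambda) \ .
$$
Since $\lambda+c_1(M_J)=\frac12(c+c_1(M_J))$ is ample on $M_J$, the right hand side equals $h^0(M_J,\lambda)$ by
Kodaira vanishing. Thus $\lambda=0$. This proves (1), and (2) follows from~\eqref{eq:RR}.

The Chern character of $T_X\oplus\Omega^1_X$ is a polynomial in the Pontryagin classes. Hence (1)
and~\eqref{eq:RR} imply
$$
\chi(X,T_X)+\chi(X,\Omega^1_X)=\chi(M_J,T)+\chi(M_J,\Omega^1)=\dim\Aut(M_J)-b_2(M) \ .
$$
As the odd Betti numbers vanish, $h^{1,q}(X)=0$ for even $q$. Therefore
$\chi(X,\Omega^1_X)\leq-h^{1,1}(X)=-b_2(M)$, and so $\chi(X,T_X)\geq\dim\Aut(M_J)$. Finally,
$H^q(X,T_X)=H^q(X,\Omega^{d-1}_X\otimes K_X^{-1})$ vanishes for $q\geq2$ by the Akizuki--Nakano theorem. This gives
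$h^0(X,T_X)\geq\chi(X,T_X)$, and proves (3).
\end{proof}

\section{Extremal rays and some consequences}\label{s:rays}

The following lemma rests on the relation between the hard Lefschetz theorem and the dimensions of the fibers of a
contraction; compare~\cite{dCM}.

\begin{lem}\label{l:nef}
In Theorem~\ref{t:index}, assume that $c_1(X)$ is divisible by an integer $\geq 2$. Then all elementary
contractions of $X$ are of fiber type, and $X$ and $M_J$ have the same nef cone.
\end{lem}
\begin{proof}
Let $f$ be an elementary contraction of $X$, and $\nu$ the pullback of an ample class. Suppose that $f$ is
birational. Let $E$ be a component of the exceptional locus, of codimension $c$, and let $s=\dim f(E)$. The length
of the extremal ray is at least $2$, so the inequality of Ionescu and Wi\'sniewski~\cite{Wi} gives
$$
\dim E+(\dim E-s)\geq d+1 \ ,
$$
that is, $s+1\leq d-2c$. As $[E]\cdot\nu^{s+1}=0$, the non-zero class $[E]\in H^{2c}(M;\R)$ is annihilated by
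$\nu^{d-2c}$. But $\nu^d\neq0$, so $\nu$ is a K\"ahler class for some invariant complex structure on $M$. This
contradicts the hard Lefschetz theorem.

Thus every facet of the nef cone of $X$ lies in $\{\nu^d=0\}$. The ample cone of $X$ is therefore the connected
component of $\{\nu^d\neq0\}$ containing $c_1(X)$.
\end{proof}

\subsection{The complete flag manifolds}

\begin{thm}\label{t:full}
Let $T$ be a maximal torus of $G$. Any Fano manifold homeomorphic to $G/T$ is biholomorphic to $G/T$.
\end{thm}
\begin{proof}
The invariant complex structures on $G/T$ are permuted transitively by the Weyl group, and their first Chern
classes are even. So Lemma~\ref{l:nef} applies to our Fano manifold $X$.

Let $f$ be an elementary contraction, with ray spanned by the class of a curve $R$. Suppose that a fiber contains an
irreducible surface $S$. Classes of degree zero on $R$ are pulled back from the base, so there is a constant
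$\kappa>0$ with $\beta^2\cdot S=\kappa(\beta\cdot R)^2$ for all $\beta\in H^2(X;\R)$. The sum of the squares of the
roots is an invariant polynomial, and hence vanishes in $H^4(G/T;\R)$. It follows that all roots vanish on $R$,
which is absurd.

Thus $f$ is of fiber type with one-dimensional fibers, and so it is a conic bundle by Ando's theorem~\cite{An}.
Since $c_1(X)$ is even, there are no degenerate conics. Occhetta, Sol\'a Conde, Watanabe and
Wi\'sniewski~\cite{OSWW} proved that a Fano manifold all of whose elementary contractions are smooth
$\C P^1$-fibrations is a complete flag manifold $G'/T'$. The coroots of $G'$ are the primitive elements of
$H_2(X;\Z)$ which, as linear forms, divide the polynomial $\nu^d$. They therefore coincide with the coroots of $G$,
and $X\cong G/T$.
\end{proof}

\subsection{The partial flag manifolds $F_n$}

Let $Z_n$ be the smooth hypersurface of bidegree $(1,1)$ in $\C P^{n+1}\times\C P^{n+1}$. This is the twistor space
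of $G_n$, and is one of the two invariant complex structures on $F_n$.

\begin{thm}\label{t:Fn}
Let $X$ be a Fano manifold homeomorphic to $F_n$, with $n\geq2$. Then $c_1^{2n+1}(X)$ equals
$$
2(n+1)^n(n+3)^n\binom{2n+1}{n}\qquad\textrm{or}\qquad(n+1)^{2n+1}\binom{2n+2}{n+1} \ .
$$
In the second case $X$ is biholomorphic to $Z_n$.
\end{thm}
\begin{proof}
By~\cite{KT}, these two numbers are different, and are the values of $c_1^{2n+1}$ for the two invariant complex
structures, the second being $Z_n$. So the first claim follows from Theorem~\ref{t:index}.

In the second case $c_1(X)=(n+1)(u+v)$, where $u$ and $v$ are the hyperplane classes of $Z_n$. One could now appeal
to~\cite{Wi2}, but a direct argument is short. By Lemma~\ref{l:nef} the class $u$ is nef on $X$. It is therefore the
pullback of an ample line bundle on a normal variety of dimension $n+1$. This line bundle has degree one, because
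$u^{n+1}v^n=1$, and it has $\chi(X,u)=n+2$ independent sections. So the variety is $\C P^{n+1}$,
see~\cite{KO,Fu}. The same holds for $v$, and we obtain a finite map $X\rightarrow\C P^{n+1}\times\C P^{n+1}$. As
$u^{n+1}v^n=u^nv^{n+1}=1$, it is birational onto a hypersurface of bidegree $(1,1)$. An irreducible hypersurface of
this bidegree is normal, so the map is an embedding.
\end{proof}

\section{Lines on a manifold homeomorphic to $G_n$}\label{s:lines}

The cohomology ring of $G_n$ is generated by the Chern classes $h\in H^2$ and $e\in H^4$ of the dual $S^*$ of the
tautological bundle. The quotient bundle has rank $n$, which gives the relation
\begin{equation}\label{eq:rel}
\sum_{j\geq0}(-1)^j\binom{n+1-j}{j}h^{n+1-2j}e^j=0 \ .
\end{equation}
In $K$-theory the tangent bundle is $(n+2)S^*-\End S$, so that
\begin{equation}\label{eq:p1}
\ch_2=\frac12p_1=\frac n2h^2-(n-2)e \ .
\end{equation}

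In this section and the next, $X$ is a Fano manifold homeomorphic to $G_n$, with $n\geq4$. We apply
Theorem~\ref{t:index}, composing the homeomorphism with complex conjugation if necessary. Together with Kodaira
vanishing it shows that $h$ is the ample generator of the Picard group, and that
\begin{equation}\label{eq:data}
-K_X=(n+2)h \ ,\qquad h^0(X,h)=\binom{n+2}{2} \ ,\qquad h^0(X,T_X)\geq(n+2)^2-1 \ .
\end{equation}

\subsection{Minimal rational curves}\label{ss:general}

By Mori's theorem, $X$ is covered by rational curves of anticanonical degree at most $2n+1$. These have degree one
with respect to $h$, and we call them \emph{lines}. We fix an irreducible covering family of lines and a general
point $x\in X$. We shall use the following standard facts; see~\cite{Ko,Hw}.

The lines of the family through $x$ are free, meaning that the pullback of $T_X$ to each of them is nef. They are
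immersed at $x$, and are parametrized by a smooth projective variety of pure dimension $n$, which may be
disconnected. Let $Y$ be one of its components. Sending a line to its tangent direction at $x$ defines a finite
morphism $\tau\colon Y\rightarrow\PP(T_xX)$, see~\cite{Ke}, which is birational onto its image, see~\cite{HM04}. We
put
$$
L=\tau^*\OO(1) \ ,
$$
an ample line bundle on $Y$. Let $C_Y\subset T_xX$ be the affine cone over $\tau(Y)$, and $V_Y$ its linear span.
For a smooth point $\alpha\in C_Y$ we denote by $T_\alpha\subset V_Y$ the tangent space of $C_Y$, which has
dimension $n+1$.

Let $D_x$ be the sum of the $V_Y$ over all components $Y$. These spaces define a distribution $D$ on a dense open
subset of $X$, with the following two properties, see~\cite{HM98} and~\cite[Section~2]{Hw}.
\begin{enumerate}
\item[(D1)] As $b_2(X)=1$, the iterated brackets of local sections of $D$ span $T_X$.
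\item[(D2)] For general $\alpha\in C_Y$ and all $\beta\in T_\alpha$, the Frobenius tensor
$\Lambda^2D_x\rightarrow T_xX/D_x$ vanishes on $\alpha\wedge\beta$.
\end{enumerate}

\subsection{The canonical class of $Y$}

Let $\pi\colon\UU\rightarrow Y$ be the universal $\C P^1$-bundle and $\mu\colon\UU\rightarrow X$ the evaluation
map. It contracts a section $\sigma$, with normal bundle $L^{-1}$, to the point $x$. We suppress $\pi^*$ from the
notation. The class $u=\mu^*h$ has degree one on the fibers and is trivial on $\sigma$. Hence
$$
u=\sigma+L \ ,\qquad u^2=uL \ ,\qquad c_1(T_\pi)=2u-L \ .
$$
Since $\mu^*e$ also restricts trivially to $\sigma$, we have $\mu^*e=ub$ for a class $b\in H^2(Y;\Z)$.

\begin{lem}\label{l:KY}
In the rational cohomology of $Y$ we have
\begin{equation}\label{eq:KY}
K_Y+nL=(n-2)b
\end{equation}
and
\begin{equation}\label{eq:cheb}
\sum_{j\geq0}(-1)^j\binom{n+1-j}{j}L^{n-j}b^j=0 \ .
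\end{equation}
\end{lem}
\begin{proof}
The second equation is obtained by applying $\pi_*\mu^*$ to~\eqref{eq:rel}. The first is an instance of a known
calculation, compare~\cite{AC}. The tangent bundle of $Y$ is the quotient of $\pi_*(\mu^*T_X(-\sigma))$ by
$\pi_*(T_\pi(-\sigma))$, and the higher direct images vanish. For a bundle $\mathcal{E}$ on $\UU$ of degree $k$ on
the fibers, the Grothendieck--Riemann--Roch theorem gives
$$
c_1(\pi_!\,\mathcal{E}(-\sigma))=\pi_*\ch_2(\mathcal{E})+\frac k2L \ ,
$$
because $\frac12c_1(T_\pi)-\sigma=\frac12L$ and $c_1(T_\pi)^2=L^2$. Using~\eqref{eq:p1} we find
$$
c_1(Y)=\Big(\frac n2L-(n-2)b+\frac{n+2}2L\Big)-L=nL-(n-2)b \ . \qedhere
$$
\end{proof}

\begin{prop}\label{p:segre}
If $K_Y+2L$ is not nef, then $(Y,L)\cong(\C P^1\times\C P^{n-1},\OO(1,1))$.
\end{prop}
\begin{proof}
By the cone theorem there is a rational curve $R\subset Y$ with $(K_Y+2L)\cdot R<0$ and $-K_Y\cdot R\leq n+1$.
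By~\eqref{eq:KY},
$$
-K_Y\cdot R=2L\cdot R+(n-2)j
$$
with $j=(L-b)\cdot R$ a positive integer. As $n\geq4$, this forces $L\cdot R=1$ and $-K_Y\cdot R=n$. In particular
$K_Y+(n-1)L$ is not nef. By adjunction theory~\cite[\S11]{Fu}, the pair $(Y,L)$ is then a projective space or a
quadric with its hyperplane bundle, or a scroll over a curve. The degrees of $R$ exclude the projective space. For
the quadric,~\eqref{eq:KY} gives $b=0$, and then~\eqref{eq:cheb} gives the contradiction $L^n=0$.

So $Y=\PP(\mathcal{E})$ and $L=\OO(1)$ for an ample bundle $\mathcal{E}$ of rank $n$ and degree $\delta=L^n$ on a
curve of genus $g$. If $f$ is the class of a fiber, then $K_Y+nL=(\delta+2g-2)f$. Thus $b=\beta f$ with
$$
(n-2)\beta=\delta+2g-2 \ .
$$
Since $b^2=0$, equation~\eqref{eq:cheb} reduces to $\delta=n\beta$. Hence $\beta=1-g$, and $\delta>0$ implies
$g=0$, $\beta=1$ and $\delta=n$. Therefore $\mathcal{E}=\OO(1)^{\oplus n}$.
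\end{proof}

\section{Vector fields and the space of lines}\label{s:fields}

The aim of this section is to prove the following.

\begin{prop}\label{p:notnef}
There is a component $Y$ for which $K_Y+2L$ is not nef.
\end{prop}

\subsection{Linear automorphisms of the cones}

Fix a component $Y$, and write $V=V_Y$ and $w=\dim V\leq2n$. If $w=n+1$, then $(Y,L)=(\C P^n,\OO(1))$ and $K_Y+2L$
is not nef. So we assume $w\geq n+2$.

Let $\fa_Y\subset\End(V)$ be the Lie algebra of the algebraic group of linear automorphisms of $C_Y$. Thus
$\eta\alpha\in T_\alpha$ for $\eta\in\fa_Y$ and smooth points $\alpha\in C_Y$. The group acts on $Y$, which is the
normalization of $\tau(Y)$. The next three lemmas give conditions on $\fa_Y$ under which $K_Y+2L$ is not nef. We do
not assume that $\tau$ is an immersion.

\begin{lem}\label{l:section}
Let $\Lambda\subset V$ be a general subspace of dimension $w-n+1$. If a non-zero element of $\fa_Y$ annihilates
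$\Lambda$, then $K_Y+2L$ is not nef.
\end{lem}
\begin{proof}
The intersection $\Gamma=\tau(Y)\cap\PP(\Lambda)$ is an irreducible curve spanning $\PP(\Lambda)$, and so it is not
a line. The automorphisms of $C_Y$ fixing $\Lambda$ pointwise form an algebraic group of positive dimension. This
contains a non-trivial algebraic one-parameter subgroup $g_t$, additive or multiplicative. The matrix $g_t$ is a
Laurent polynomial in $t$. After inverting $t$ if necessary, its term of highest degree is $t^kN$ with $k>0$. Note
that $N\Lambda=0$. Fix a non-zero vector $v$ in the image of $N$.

For a general point $[\alpha]\in\Gamma$ we have $T_\alpha+\Lambda=V$ by transversality. So there is a
$\beta\in T_\alpha$ with $N\beta=v$. Choose an arc $\alpha(\epsilon)=\alpha+\epsilon\beta+O(\epsilon^2)$ in $C_Y$.
For every $z\in\C$,
$$
\lim_{t\rightarrow\infty}g_t\,\alpha(zt^{-k})=\alpha+zv \ .
$$
Thus $\tau(Y)$ contains the line joining $[\alpha]$ to $[v]$. These lines lift to infinitely many rational curves
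$R\subset Y$ with $L\cdot R=1$, and all of them meet the finite set $\tau^{-1}[v]$. They pass through general points
of $Y$, and so they are free. A free rational curve which moves with one point fixed has $-K_Y\cdot R\geq3$. Hence
$(K_Y+2L)\cdot R<0$.
\end{proof}

\begin{lem}\label{l:nilp}
If $\fa_Y$ contains a nilpotent element $\eta\neq0$ with $\rk\eta+\rk\eta^2\leq n-1$, then $K_Y+2L$ is not nef.
\end{lem}
\begin{proof}
Let $k$ be maximal with $\eta^k\neq0$, and let $s=\rk\eta^k$. Then $\eta$ has $s$ Jordan blocks of size $k+1$, so
that $(2k-1)s\leq n-1$. This implies
\begin{equation}\label{eq:ks}
2k\leq n+1-s \ .
\end{equation}

The action of $\exp(t\eta)$ extends to a morphism $F\colon\C P^1\times Y^\circ\rightarrow Y$ for a dense open subset
$Y^\circ\subset Y$. For general $y\in Y^\circ$, the orbit $f=F(\,\cdot\,,y)$ has degree $k$ with respect to $L$. The
derivative of $F$ in the second variable is a homomorphism
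$$
T_yY\otimes\OO_{\C P^1}\longrightarrow f^*T_Y \ ,
$$
which is an isomorphism for $t\neq\infty$. The set $F(\infty,Y^\circ)$ lies over $\PP(\operatorname{im}\eta^k)$. As
$\tau$ is finite, the homomorphism has rank at most $s-1$ at $\infty$. Moreover, it sends the vector tangent to the
orbit to $df(\partial_t)$, which vanishes at $\infty$ to order at least two. So its determinant vanishes at $\infty$
to order at least $n-s+2$. By~\eqref{eq:ks},
$$
\deg f^*T_Y\geq n-s+2>2k=2\deg f^*L \ . \qedhere
$$
\end{proof}

\begin{lem}\label{l:euler}
Let $\alpha\in C_Y$ be general. Suppose that $\eta\in\fa_Y$ satisfies $\eta\alpha=2\alpha$ and induces the identity
on $T_\alpha/\C\alpha$. If $w=2n$, suppose in addition that $\eta(V)\subset T_\alpha$. Then $K_Y+2L$ is not nef.
\end{lem}
\begin{proof}
Let $y\in Y$ be the point corresponding to $\alpha$. Filter $V^*\subset H^0(Y,L)$ by the order of vanishing at $y$.
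Let $s_j$ be the dimension of the $j$th graded piece, and $m$ the highest order that occurs. We have $s_0=1$,
$s_1=n$ and $m\geq2$. Since $y$ is general, $s_j\geq1$ for all $j\leq m$: differentiating a family of sections with
respect to the point $y$ lowers the order of vanishing by one.

The element $2-\eta$ annihilates $\alpha$ and acts as the identity on $T_yY$. Its eigenvalues on $V$ are therefore
the integers $0\leq j\leq m$, with multiplicities $s_j$. Its semisimple part generates a $\C^*$-action on $Y$ for
which $y$ is the source, with all weights equal to one. The closure $R$ of a general orbit has $L\cdot R=m$. The sink
maps finitely to the projectivization of the top weight space, and so has dimension at most $s_m-1$. Now
$-K_Y\cdot R$ is the sum of the absolute values of the weights at the two ends of $R$. Hence
$$
-K_Y\cdot R\geq n+(n-s_m+1) \ ,
$$
and in any case $-K_Y\cdot R\geq n+1$.

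If $w<2n$, then $1+n+(m-2)+s_m\leq w$ gives $m\leq n-s_m$, and so $-K_Y\cdot R>2m$. If $w=2n$, then $\eta$ vanishes
on $V/T_\alpha$, so that $m=2$. In this case $-K_Y\cdot R\geq n+1>2m$, because $n\geq4$.
\end{proof}

\subsection{The proof of Proposition~\ref{p:notnef}}

Suppose that $K_Y+2L$ is nef for all components $Y$.

If a vector field $\xi$ vanishes at $y\in X$, we write $d\xi_y\in\End(T_yX)$ for its linearization. It is given by
$d\xi_y(v)=[\tilde v,\xi](y)$, where $\tilde v$ is any local extension of $v$. A global vector field preserves the
family of lines. So, if it vanishes at $x$, then its linearization restricts to an element of $\fa_Y$ for every $Y$.
For $y$ near $x$, put
$$
\fn_y=\{\xi\in H^0(X,T_X)\ \vert\ \xi(y)=0 \ ,\ d\xi_y(D_y)=0\} \ .
$$
Since $x$ is general, these spaces form a holomorphic vector bundle near $x$.

\smallskip\noindent
\emph{Step 1: the space $\fn_x$ is non-zero.}
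By~\eqref{eq:data}, the vector fields vanishing at $x$ form a space of dimension at least
$$
(n+2)^2-1-2n=(n+1)^2+2 \ .
$$
Fix one component $Y$, with $w=\dim V_Y$. Choose $w-n+1$ smooth points of $C_Y$ spanning a general subspace
$\Lambda\subset V_Y$. Then choose at most $2n-w$ smooth points of the other cones which, together with $V_Y$, span
$D_x$. This gives at most $n+1$ vectors $\alpha$. For each of them $d\xi_x(\alpha)$ lies in $T_\alpha$, so its
vanishing imposes at most $n+1$ linear conditions on $\xi$. Thus there is a $\xi\neq0$ whose linearization
annihilates all the chosen vectors. By Lemma~\ref{l:section} it annihilates $V_Y$, and so $\xi\in\fn_x$.

\smallskip\noindent
\emph{Step 2: the second order term.}
For $\xi\in\fn_x$ and $u,v\in D_x$, define
$$
A(u,v)=[\tilde u,[\tilde v,\xi]](x)\in D_x \ ,
$$
where $\tilde u$ and $\tilde v$ are now local sections of $D$. Since $[\tilde v,\xi]$ is a section of $D$ vanishing
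at $x$, and $d\xi_x(D_x)=0$, this does not depend on the extensions. The Jacobi identity gives
\begin{equation}\label{eq:jacobi}
A(u,v)-A(v,u)=d\xi_x([\tilde u,\tilde v](x)) \ .
\end{equation}
It also shows that $d\xi_x$ maps each term of the derived flag of $D$ into the preceding one. So $d\xi_x$ is
nilpotent by (D1).

Extend $\xi$ to a local section $y\mapsto\xi_y$ of the bundle $\fn$, and let $\xi'\in H^0(X,T_X)$ be the derivative
of this section in the direction $u$. Differentiating the identities $\xi_y(y)=0$ and $[\tilde v,\xi_y](y)=0$, we
find that $\xi'(x)=0$ and that $d\xi'_x=-A(u,\cdot)$ on $D_x$. This has two consequences. First,
\begin{equation}\label{eq:aut}
A(u,\cdot)\vert_{V_Y}\in\fa_Y\qquad\textrm{for all } u\in D_x \textrm{ and all } Y \ .
\end{equation}
Second, suppose that $A$ vanished for all elements of $\fn$, at all points near $x$. Then the subspace
$\fn_y\subset H^0(X,T_X)$ would be constant along $D$, and hence constant by (D1). Its elements would vanish on an
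open set, contrary to Step~1. As $x$ is general, we can therefore fix $\xi\in\fn_x$ with $A\neq0$.

The flow of $\xi$ acts trivially on $D_x$, and hence on the space of lines through $x$. So $\xi$ is tangent to each
of these lines, and induces a vector field on its normalization which vanishes to second order at $x$. It follows
that
$$
A(\alpha,\alpha)=\lambda(\alpha)\alpha
$$
on each $C_Y$, for a rational function $\lambda$. A vector field on $\C P^1$ cannot have a triple zero, so for
general $\alpha$ we have $\lambda(\alpha)=0$ only if $\xi$ vanishes along the corresponding line. We differentiate
the last equation in a direction $\beta\in T_\alpha$. By (D2) and~\eqref{eq:jacobi} we have
$A(\alpha,\beta)=A(\beta,\alpha)$, and thus
\begin{equation}\label{eq:diff}
2A(\alpha,\beta)=\lambda(\alpha)\beta+d\lambda(\beta)\alpha\qquad\textrm{for}\qquad\beta\in T_\alpha \ .
\end{equation}

\smallskip\noindent
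\emph{Step 3: the contradiction.}
Since the cones span $D_x$, there is a component $Y$ such that $\eta=A(\alpha,\cdot)\in\End(D_x)$ is non-zero for
general $\alpha\in C_Y$.

Suppose first that $\lambda$ does not vanish identically on $C_Y$. We rescale $\xi$ so that $\lambda(\alpha)=2$.
By~\eqref{eq:diff}, $\eta\alpha=2\alpha$, and $\eta$ induces the identity on $T_\alpha/\C\alpha$. If $\dim V_Y=2n$,
then $d\xi_x=0$ and $A$ is symmetric. In that case $\eta v=A(v,\alpha)\in T_\alpha$ for all $v$,
by~\eqref{eq:aut}. So Lemma~\ref{l:euler} applies, and gives a contradiction.

Suppose now that $\lambda=0$ on $C_Y$. Then $\xi$ vanishes along the line $\ell$ tangent to $\alpha$. The
characteristic polynomial of $d\xi_y$ is holomorphic in $y\in\ell$, and therefore constant. Thus $d\xi_y$ is
nilpotent for all $y\in\ell$. The restrictions of these endomorphisms to $D_y$ form a family which vanishes at
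$y=x$, and whose derivative there is $\eta$. Hence $\eta$ is nilpotent.

By~\eqref{eq:diff} we have $\eta(T_\alpha)=0$, so that
$$
\rk\eta\leq\dim D_x-(n+1) \ .
$$
For $v\in D_x$, equations~\eqref{eq:jacobi} and~\eqref{eq:aut} show that $\eta v$ is the sum of
$A(v,\alpha)\in T_\alpha$ and an element of the image of $d\xi_x$. Therefore
$$
\rk\eta^2\leq\rk d\xi_x\leq2n-\dim D_x \ .
$$
Adding the two inequalities gives $\rk\eta+\rk\eta^2\leq n-1$. There is a component $Y'$, possibly different from
$Y$, such that $\eta$ is non-zero on $V_{Y'}$. By~\eqref{eq:aut} we can apply Lemma~\ref{l:nilp} to $Y'$, and again
we have a contradiction. This completes the proof of Proposition~\ref{p:notnef}. \qed

\section{The rigidity of $G_n$}\label{s:main}

We now prove the main result.

\begin{thm}\label{t:main}
Let $X$ be a compact K\"ahler manifold homeomorphic to $G_n$. If $K_X$ is not ample, then $X$ is biholomorphic to
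$G_n$.
\end{thm}
\begin{proof}
Since $b_2(X)=1$, the manifold $X$ is projective, and $c_1(X)$ is a non-negative multiple of an ample class. If
$c_1(X)=0$, then $n$ is even, and~\eqref{eq:RR} gives
$$
\chi(X,\OO_X)=\pm\chi\Big(G_n,-\frac{n+2}2h\Big)=0 \ .
$$
This is impossible because $X$ has no cohomology in odd degrees. So $X$ is Fano, and by Theorem~\ref{t:index} it has
index $n+2$ and the same degree as $G_n$. For $n\leq2$ the claim follows from the theorem of Kobayashi and
Ochiai~\cite{KO}, and for $n=3$ from Fujita's classification of del Pezzo manifolds~\cite[\S8]{Fu}.

Let $n\geq4$. Mok~\cite{Mok} proved that a Fano manifold with $b_2=1$ is biholomorphic to a given irreducible
Hermitian symmetric space if, for some family of minimal rational curves, the variety of tangent directions at a
general point is projectively equivalent to that of the symmetric space. For $G_n$ this variety is the Segre variety
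$\C P^1\times\C P^{n-1}\subset\C P^{2n-1}$. By Propositions~\ref{p:segre} and~\ref{p:notnef}, at a general point
$x\in X$ there is a component $Y$ with $(Y,L)\cong(\C P^1\times\C P^{n-1},\OO(1,1))$. Thus $\tau$ is the Segre
embedding followed by the projectivization of a linear map
$$
\theta\colon\C^2\otimes\C^n\longrightarrow T_xX \ .
$$
We have to show that $\theta$ is an isomorphism, and that there are no tangent directions outside $\tau(Y)$. For
this we use the value of $h^0(X,h)$ in~\eqref{eq:data}.

\smallskip\noindent
\emph{Step 1: projective spaces in $X$.}
The variety $Y$ is rigid, so its deformations form a trivial family over a small neighborhood $U$ of $x$. Let
$z=(y,t)$ be a point of $Z=U\times\C P^1$. The universal family of lines through $y$, restricted to
$\{t\}\times\C P^{n-1}$, has a section with normal bundle $\OO(-1)$. It is therefore the blowup of $\C P^n$ at a
point, and the evaluation map descends to a finite morphism
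$$
\phi_z\colon\C P^n\longrightarrow X \ .
$$
We denote its image by $\Pi_z$. We have $\phi_z^*h=\OO(1)$, and $\phi_z^*e=0$ because $b$ is pulled back from
$\C P^1$. As $h$ and $e$ generate the cohomology ring, $\phi_z$ represents the same homology class as the Schubert
variety of $2$-planes containing a fixed line. This class has self-intersection number one. Hence \emph{any two of
the $\Pi_z$ intersect.}

All the lines under consideration are free, so the total evaluation map, with $y$ varying in $U$, is a submersion
onto an open subset of $X$. By counting dimensions, \emph{a given subvariety of dimension less than $n$ is disjoint
from $\Pi_z$ for general $z$.}

\smallskip\noindent
\emph{Step 2: for general $z$ the map $\phi_z$ is an embedding.}
Fix $z$. By Step~1, a general $\Pi_{z'}$ meets $\Pi_z$, and misses the image of any given hyperplane in $\C P^n$.
Inductively, if $z_1,\ldots,z_j$ are general and $j\leq n+1$, then
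$\phi_z^{-1}(\Pi_{z_1}\cup\ldots\cup\Pi_{z_j})$ contains $j$ linearly independent points.

Now take general points $z_0,\ldots,z_n\in Z$. The sections of $h$ vanishing on
$\Pi_{z_0},\ldots,\Pi_{z_{j-1}}$ pull back under $\phi_{z_j}$ to a space of linear forms of dimension at most
$n+1-j$. A section vanishing on all of $\Pi_{z_0},\ldots,\Pi_{z_n}$ vanishes on a general $\Pi_z$, and so is zero.
If $r$ is the rank of the map $\phi_{z_0}^*\colon H^0(X,h)\rightarrow H^0(\C P^n,\OO(1))$, we conclude that
$$
\binom{n+2}{2}=h^0(X,h)\leq r+n+(n-1)+\ldots+1 \ .
$$
Thus $r=n+1$, and $\phi_{z_0}$ is an embedding.

\smallskip\noindent
\emph{Step 3: the map $\theta$ is an isomorphism.}
By Step~2 we may choose a basis $e_1,e_2$ of $\C^2$ such that $\Pi=\Pi_{(x,[e_1])}$ is an embedded $\C P^n$. Its
tangent space at $x$ is $\theta(e_1\otimes\C^n)$. Let $N$ be its normal bundle, and let $\ell\subset\Pi$ be the line
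through $x$ with direction $\theta(e_1\otimes a)$, where $0\neq a\in\C^n$. The bundle $N\vert_\ell$ is nef, being a
quotient of $T_X\vert_\ell$, and has degree $(n+2)-(n+1)=1$.

The tangent space of $Y$ at $\ell$ consists of the sections of the normal bundle of $\ell$ which vanish at $x$. Those
tangent to $\Pi$ form the tangent space of $\{[e_1]\}\times\C P^{n-1}$. So moving $\ell$ in the direction of the
factor $\C P^1$ gives a non-zero section of $N\vert_\ell$ which vanishes at $x$. In a nef bundle of degree one this
zero must be simple. The derivative of the section at $x$ is $\theta(e_2\otimes a)$ modulo $T_x\Pi$. Thus
$\theta(e_2\otimes a)\notin\theta(e_1\otimes\C^n)$ for all $a\neq0$, and $\theta$ is an isomorphism.

\smallskip\noindent
\emph{Step 4: there are no other tangent directions.}
Suppose that $s\in H^0(X,h)$ vanishes to third order at $x$. Then $s$ vanishes on every line $\ell$ through $x$, and
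$ds$ is a section of $(\Omega^1_X\otimes h)\vert_\ell$ with a double zero. As $\ell$ is free, the summands of this
bundle have degree at most one, so that $ds=0$ along $\ell$. Hence $s$ vanishes to second order along $\Pi$. Every
$\Pi_z$ meets $\Pi$, so the linear form $\phi_z^*s$ vanishes to second order at some point, and is zero. Therefore
$s=0$.

It follows that the sections vanishing to second order at $x$ are determined by their quadratic terms. They give a
space of quadrics on $T_xX$ of dimension at least
$$
\binom{n+2}{2}-1-2n=\binom n2 \ .
$$
These sections vanish on all lines through $x$, so the quadrics vanish on all their tangent directions. The Segre
variety $\tau(Y)$ lies on exactly $\binom n2$ independent quadrics, and is their intersection. Thus $\tau(Y)$ is the
whole variety of tangent directions, and Mok's theorem shows that $X\cong G_n$.
\end{proof}

\section{Final remarks}\label{s:final}

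The homeomorphism entered our proofs only through an isomorphism of integral cohomology rings preserving the rational
Pontryagin classes. No assumption was made about the other Chern classes, or about the linear system of the ample
generator.

Theorems~\ref{t:full} and~\ref{t:main} do not extend verbatim to all generalized flag manifolds. Pasquier and
Perrin~\cite{PP} found a non-homogeneous Fano specialization of the Grassmannian of isotropic $2$-planes in $\C^7$,
and the standard complex structure on $F_2$ also has one, see~\cite{WW}. In these examples the inequality in
Theorem~\ref{t:index} is strict. For this reason the first case of Theorem~\ref{t:Fn} needs a further analysis,
which we have not carried out. The general statement suggested by our results is that every Fano manifold
homeomorphic to a generalized flag manifold is a specialization of an invariant complex structure.

Two questions about Grassmannians remain open. The first is whether $G_n$ has a complex structure with ample
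canonical bundle. For $n=2$ this is a case of the question left open by Brieskorn. The second concerns the
Grassmannians of higher rank. Theorem~\ref{t:index} applies to them and provides the vector fields. However, their
index is in general too small for Mori's theorem to guarantee the existence of lines, which was the starting point of
Section~\ref{s:lines}.

\begin{thebibliography}{99}

\bibitem{An} T.~Ando, \emph{On extremal rays of the higher dimensional varieties}, Invent. Math. \textbf{81} (1985), 347--357.

\bibitem{AC} C.~Araujo and A.-M.~Castravet, \emph{Polarized minimal families of rational curves and higher Fano manifolds}, Amer. J. Math. \textbf{134} (2012), 87--107.

\bibitem{BM} S.~Bando and T.~Mabuchi, \emph{Uniqueness of Einstein K\"ahler metrics modulo connected group actions}, Adv. Stud. Pure Math. \textbf{10} (1987), 11--40.

\bibitem{BH} A.~Borel and F.~Hirzebruch, \emph{Characteristic classes and homogeneous spaces I, II}, Amer. J. Math. \textbf{80} (1958), 458--538, and \textbf{81} (1959), 315--382.

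\bibitem{Bott} R.~Bott, \emph{Homogeneous vector bundles}, Ann. of Math. \textbf{66} (1957), 203--248.

\bibitem{Br} E.~Brieskorn, \emph{Ein Satz \"uber die komplexen Quadriken}, Math. Ann. \textbf{155} (1964), 184--193.

\bibitem{dCM} M.~A.~de Cataldo and L.~Migliorini, \emph{The hard Lefschetz theorem and the topology of semismall maps}, Ann. Sci. \'Ecole Norm. Sup. \textbf{35} (2002), 759--772.

\bibitem{FH} B.~Fu and J.-M.~Hwang, \emph{Classification of non-degenerate projective varieties with non-zero prolongation and application to target rigidity}, Invent. Math. \textbf{189} (2012), 457--513.

\bibitem{Fu} T.~Fujita, \emph{Classification theories of polarized varieties}, Cambridge University Press, 1990.

\bibitem{HK} F.~Hirzebruch and K.~Kodaira, \emph{On the complex projective spaces}, J. Math. Pures Appl. \textbf{36} (1957), 201--216.

\bibitem{Hw} J.-M.~Hwang, \emph{Geometry of minimal rational curves on Fano manifolds}, ICTP Lect. Notes \textbf{6} (2001), 335--393.

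\bibitem{HM98} J.-M.~Hwang and N.~Mok, \emph{Rigidity of irreducible Hermitian symmetric spaces of the compact type under K\"ahler deformation}, Invent. Math. \textbf{131} (1998), 393--418.

\bibitem{HM04} J.-M.~Hwang and N.~Mok, \emph{Birationality of the tangent map for minimal rational curves}, Asian J. Math. \textbf{8} (2004), 51--63.

\bibitem{HM05} J.-M.~Hwang and N.~Mok, \emph{Prolongations of infinitesimal linear automorphisms of projective varieties and rigidity of rational homogeneous spaces of Picard number $1$ under K\"ahler deformation}, Invent. Math. \textbf{160} (2005), 591--645.

\bibitem{Ke} S.~Kebekus, \emph{Families of singular rational curves}, J. Algebraic Geom. \textbf{11} (2002), 245--256.

\bibitem{KO} S.~Kobayashi and T.~Ochiai, \emph{Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. \textbf{13} (1973), 31--47.

\bibitem{Ko} J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

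\bibitem{KT} D.~Kotschick and S.~Terzi\'c, \emph{Chern numbers and the geometry of partial flag manifolds}, Comment. Math. Helv. \textbf{84} (2009), 587--616.

\bibitem{KTh} D.~Kotschick and D.~K.~Thung, \emph{The complex geometry of two exceptional flag manifolds}, arXiv:1910.02557.

\bibitem{Mok} N.~Mok, \emph{Recognizing certain rational homogeneous manifolds of Picard number $1$ from their varieties of minimal rational tangents}, AMS/IP Stud. Adv. Math. \textbf{42} (2008), 41--61.

\bibitem{No} S.~P.~Novikov, \emph{Topological invariance of rational Pontrjagin classes}, Soviet Math. Dokl. \textbf{6} (1965), 921--923.

\bibitem{OSWW} G.~Occhetta, L.~E.~Sol\'a Conde, K.~Watanabe and J.~A.~Wi\'sniewski, \emph{Fano manifolds whose elementary contractions are smooth $\PP^1$-fibrations: a geometric characterization of flag varieties}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{17} (2017), 573--607.

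\bibitem{PP} B.~Pasquier and N.~Perrin, \emph{Local rigidity of quasi-regular varieties}, Math. Z. \textbf{265} (2010), 589--600.

\bibitem{WW} A.~Weber and J.~A.~Wi\'sniewski, \emph{On rigidity of flag manifolds}, Int. Math. Res. Not. (2018), 2967--2979.

\bibitem{Wi} J.~A.~Wi\'sniewski, \emph{On contractions of extremal rays of Fano manifolds}, J. Reine Angew. Math. \textbf{417} (1991), 141--157.

\bibitem{Wi2} J.~A.~Wi\'sniewski, \emph{On Fano manifolds of large index}, Manuscripta Math. \textbf{70} (1991), 145--152.

\bibitem{Yau} S.-T.~Yau, \emph{Calabi's conjecture and some new results in algebraic geometry}, Proc. Nat. Acad. Sci. USA \textbf{74} (1977), 1798--1799.

\end{thebibliography}

\end{document}
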